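\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\numberwithin{equation}{section}
\theoremstyle{change}
\theoremheaderfont{\scshape}
\newtheorem{defin}{Definition}[section]
\newtheorem{defprop}[defin]{Definition/Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{coro}[defin]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{rema}[defin]{Remark}
\newtheorem{noname}[defin]{}
\newcommand{\prf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

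\title{Twisted Sectors of Conformal Nets\\ and a Parallelogram Inequality for Their Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two results on a diffeomorphism covariant chiral conformal field theory $A$ of
central charge $c$. Neither assumes rationality. The first is an inequality
$h(\rho\sigma)+h(\rho\ol\sigma)\le 2a+2b$ for the lowest energies in fusion products of
twisted representations $\sigma,\rho$ having energy eigenvalues $a,b$.

The second is that every automorphism $g$ of $A$, of finite or infinite order, has an
irreducible $g$-twisted representation of lowest energy at most $c/16$. The constant is
optimal. M\"uger had proved existence, without a bound, for finite groups acting on
completely rational theories. Twisted sectors with the same bound exist for non-invertible
symmetries, i.e.\ vacuum preserving completely positive maps fixing the stress tensor.
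It follows that a conformal net admitting a proper conformal extension has an irreducible
representation of lowest weight $0<h\le c/16$.
\end{abstract}

\section{Introduction}

A symmetry $g$ of a chiral conformal field theory $A$ should come with twisted
representations, in which an observable carried once around the circle returns as its
$g$-transform. M\"uger \cite{mue} organized these into a braided crossed $G$-category,
from which the representations of the orbifold $A^G$ can be recovered when $G$ is finite.
He then proved \cite[Theorem 4.2]{mue} that this category has objects of every degree,
provided that $A$ is completely rational and $G$ is finite. His argument passes through the
modularity of $\mathrm{Rep}\,A^G$, and he asked for a direct one \cite[Remark 4.3]{mue}.
It does not say at which energies the twisted sectors lie.

We give a direct construction that needs neither hypothesis and that locates the sectors.
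We assume diffeomorphism covariance, which \cite{mue} does not, so that $A$ has a central
charge $c$ and each twisted representation $\sigma$ has a canonical conformal Hamiltonian.
Write $h(\sigma)$ for the infimum of its spectrum. We show that every automorphism $g$ has
an irreducible $g$-twisted representation with
\begin{equation}\label{e-main} h(\sigma)\le \frac c{16}. \end{equation}
The constant cannot be lowered, even for involutions of completely rational theories.

The symmetry need not be invertible. An arbitrary conformal subnet $B\subset A$ containing
the stress tensor is the fixpoint net of a set of completely positive maps
\cite{bis,bdg}. We define sectors twisted by such a map $\phi$ and prove that there always
is one satisfying (\ref{e-main}) (Theorem \ref{t-main}). One consequence can be stated
without mentioning twists: if all non-vacuum irreducible representations of a conformal net
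have lowest weight greater than $c/16$, then the net has no proper conformal extension
(Corollary \ref{c-ext}).

These results rest on a general property of fusion. If $a$ and $b$ are energy eigenvalues
of twisted representations $\sigma$ and $\rho$, then
\begin{equation}\label{e-par} h(\rho\sigma)+h(\rho\ol\sigma)\le 2a+2b. \end{equation}
For the charged sectors of the $U(1)$-current this is the parallelogram law, with equality.
In general the representations may have infinite dimension and their twists need not
commute. To obtain (\ref{e-main}) we apply (\ref{e-par}) to $A\otimes A$, taking for
$\sigma$ the representation twisted by the flip, whose lowest energy is $c/16$, and for
$\rho$ its transform under $\phi\otimes\id$. No characters or modular forms are used.

We turn to earlier work. Mar\'{\i}n-Salvador \cite{ms1,ms2} has constructed the crossed
balanced category of twisted representations and proved the orbifold equivalence for finite
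groups without rationality, and has computed the Heisenberg example \cite{ms3}. Twisted
sectors of particular models are constructed in \cite{lx,klx,dx}, and the flip sector that we
use is due to Longo and Xu \cite{lx}. Bischoff \cite{bis} extended the orbifold picture to
finite hypergroups, with a graded category of solitons in the completely rational case.
For $C_2$-cofinite vertex operator algebras and automorphisms of finite order, existence
of twisted modules is proved in \cite{dlm}. We have found neither a general existence
theorem for conformal nets nor the inequalities (\ref{e-main}), (\ref{e-par}) in the
literature.

Our treatment of fusion follows \cite{was,gui,ms1}. The combination of reflection
positivity with the maximum principle is borrowed from the bounds on chaos and causality in
\cite{mss,hjk}, cf.\ also \cite{ch}. Four-point functions of flip twist fields are used to
bound spectra in \cite{hmr}. For WZW models, inequalities between conformal weights of a shape
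similar to (\ref{e-par}) follow from the positivity of bundles of conformal blocks \cite{fak}.

Section \ref{s-sol} introduces solitons, their twists, and two constructions on them.
Section \ref{s-par} proves (\ref{e-par}). Section \ref{s-low} contains the existence
theorems, the application to extensions, and the examples showing optimality.

\section{Solitons and Twisted Representations in Chiral CFT}\label{s-sol}

\subsection{Conformal nets on the covering line}

Throughout, $A\ne\mathbb C$ is a conformal net. Thus $A$ is an irreducible local M\"obius
covariant net on $S^1$, and the M\"obius representation extends to a strongly continuous
projective representation $U$ of $\mathrm{Diff}^+(S^1)$ which acts covariantly and satisfies
$U(\gamma)\in A(I)$ for $\gamma$ supported in $I$. These local unitaries generate the
Virasoro subnet $\Vir\subset A$, of central charge $c$. The vacuum space, vector and state
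are $H_0,\Omega,\omega$. Hilbert spaces are separable, and inner products are linear in the
second variable.

We work on the cover $\theta\mapsto e^{i\theta}$. An {\it interval} is a set
$I=(p,q)\subset\R$ with $0<q-p<2\pi$, and $A(I)$ is the algebra of its image. We put
\[ I^-=(q-2\pi,p),\qquad I^+=I^-+2\pi,\qquad P=(0,\pi),\qquad r(\theta)=-\theta. \]
Note that $(I^+)^-=I$. Let $\cD$ be the group of diffeomorphisms of $\R$ commuting with the
shift by $2\pi$. It is generated by elements supported in $I+2\pi\Z$, with $I$ arbitrarily
short; we say that these are supported in $I$. It contains the universal cover $\cM$ of the
M\"obius group. Let $\delta_t,\kappa_s\in\cM$ be the one-parameter groups that multiply
$\tan(\theta/2)$ by $e^t$ and $\tan(\theta/2-\pi/4)$ by $e^{-s}$, respectively.

In any unitary representation of $\cM$ we write $e^{i\alpha L_0}$ for the rotations, and we
define $\Delta$ by $\Delta^{it}=U(\delta_{-2\pi t})$. For complex $z$ we put
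$U(\delta_z)=\Delta^{-iz/2\pi}$, so that $U(\delta_{i\pi})=\Delta^{1/2}$. Conjugation with the
rotation by $\pm\pi$ inverts $\Delta$, $\delta_t$ and $\kappa_s$.

\begin{noname}\label{facts}
We use the following known facts.
\begin{enumerate}
\item The $A(I)$ are type III factors. They satisfy additivity, Haag duality
$A(I)'=A(I^-)$ and the Reeh--Schlieder property \cite{gl}, as well as the split property
\cite{mtw}.
\item On $H_0$, $\Delta$ is the modular operator of $(A(P),\Omega)$. The modular conjugation
$\cJ$ satisfies $\cJ A(I)\cJ=A(rI)$, and $U(\delta_t)$ tends weakly to the projection onto
$\Omega$ as $t\to\pm\infty$ \cite{gl}.
\item The extension $U$ is unique \cite[Theorem 6.10]{cklw}. Hence
$\cJ U(\gamma)\cJ=U(r\gamma r)$ projectively. For the same reason every {\it automorphism}
$g$ of $A$, i.e.\ every unitary fixing $\Omega$ whose adjoint action $\beta_g$ preserves each
$A(I)$, commutes with $U$.
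\item For each representation $\lambda$ of $\Vir$ there is a unique projective
representation $U_\lambda$ of $\cD$ with $U_\lambda(\gamma)=\lambda_I(U(\gamma))$ for $\gamma$
supported in $I$ \cite{dfk,hen}. Its restriction to $\cM$ has a unique lift to a unitary
representation, which is strongly continuous and has $L_0\ge0$ \cite{wei}. On $\cM$ we always use
this lift.
\end{enumerate}
Every element of $\cM$ is a product of commutators, in which phases cancel. So for
$\gamma\in\cM$ the operator $U_\lambda(\gamma)$ is a word in operators
$\lambda_I(U(\gamma_j))$, and the word does not depend on $\lambda$.
\end{noname}

\begin{lemma}\label{l-bdl}
In a positive energy representation of $\cM$ the following hold.

(i) For $s\ge0$, $U(\kappa_s)$ preserves $D(\Delta^{1/4})$, and there
$\Delta^{1/4}U(\kappa_s)=e^{-sL_0}\Delta^{1/4}$.

(ii) If $\gamma\in\cM$ and $\ol{\gamma P}\subset P$, then $U(\gamma)$ preserves
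$D(\Delta^{1/2})$, and there $\Delta^{1/2}U(\gamma)=U(r\gamma r)\Delta^{1/2}$.
\end{lemma}

\prf By \cite[Section 2]{bdl}, $\Delta^{1/4}U(\kappa_s)\Delta^{-1/4}$ is defined on a core for
$\Delta^{-1/4}$ and agrees there with $e^{-sL_0}$. Taking closures gives (i). Combining (i)
with its conjugate under the rotation by $\pi$ we find, for $v\in D(\Delta^{1/2})$,
\[ \Delta^{1/4}U(\kappa_s)v=e^{-sL_0}\Delta^{1/4}v=\Delta^{-1/4}U(\kappa_{-s})\Delta^{1/2}v. \]
This is (ii) for $\gamma=\kappa_s$, since $r\kappa_sr=\kappa_{-s}$. A general $\gamma$ as in (ii)
has the form $\delta_t\kappa_s\delta_{t'}$ with $s>0$, and $r$ commutes with $\delta_t$. \qed

\subsection{Solitons and their twists}

\begin{defin}
A soliton $\sigma$ is a family of normal unital representations $\sigma_I$ of the $A(I)$ on a
Hilbert space $H_\sigma\neq0$, compatible with inclusions of intervals, such that
$\sigma_{I+2\pi}=\sigma_I$ on $\Vir(I)$. It is a $g$-twisted representation if
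$\sigma_{I+2\pi}=\sigma_I\circ\beta_g$ for all $I$.
\end{defin}

A soliton restricts to a representation of $\Vir$, so \ref{facts}.4 provides $U_\sigma$ and
$L_0^\sigma$. We put $h(\sigma)=\inf\mathrm{spec}\,L_0^\sigma$, and we omit the label $\sigma$
when the Hilbert space is clear. Solitons are local and covariant:
\[ [\sigma_I(A(I)),\sigma_{I^\pm}(A(I^\pm))]=0,\qquad
   \Ad U_\sigma(\gamma)\circ\sigma_I=\sigma_{\gamma I}\circ\Ad U(\gamma). \]
Indeed, additivity and normality reduce both statements to short intervals and to $\gamma$
of short support. After shifting the support by a multiple of $2\pi$, they become
computations in a single $\sigma_K$.

Let $C:H_\sigma\to\ol{H_\sigma}$ be the canonical antiunitary. The {\it conjugate} soliton is
$\ol\sigma_I(x)=C\sigma_{rI}(\cJ x\cJ)C^{-1}$. It has
$U_{\ol\sigma}(\gamma)=CU_\sigma(r\gamma r)C^{-1}$, hence
\[ L_0^{\ol\sigma}=CL_0^\sigma C^{-1},\qquad \Delta_{\ol\sigma}=C\Delta_\sigma^{-1}C^{-1}. \]
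If $\sigma$ is $g$-twisted then $\ol\sigma$ is $g^{-1}$-twisted, because $g$ commutes with $\cJ$.

Let $\cB_\sigma(I)$ be the space of bounded operators $\xi:H_0\to H_\sigma$ such that
$\xi x=\sigma_{I^-}(x)\xi$ for $x\in A(I^-)$. It increases with $I$, is stable under left
multiplication by $\sigma_I(A(I))$, and contains a unitary by the type III property. By Haag
duality $\xi^*\zeta\in A(I)$ for $\xi,\zeta\in\cB_\sigma(I)$. By covariance
\[ \gamma\cdot\xi:=U_\sigma(\gamma)\,\xi\,U(\gamma)^*\in\cB_\sigma(\gamma I). \]
A vector $v$ is {\it $I$-bounded}, with bound $M$, if $\|\sigma_{I^-}(x)v\|\le M\|x\Omega\|$ for
all $x\in A(I^-)$. Equivalently, $v=\xi\Omega$ for a (unique) $\xi\in\cB_\sigma(I)$ with
$\|\xi\|\le M$. The $I$-bounded vectors are dense.

\begin{rema}
Let $\sigma$ be $g$-twisted and $u\in\cB_\sigma(I)$ unitary. Then $u^*\sigma(\cdot)u$ is the
identity on $A(I^-)$ and equals $\beta_g$ on $A(I^+)$. Cutting the circle at a point outside
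$\ol I$, one obtains a transportable $g$-localized endomorphism in the sense of \cite{mue}.
See \cite{ms1} for the comparison of the two pictures.
\end{rema}

The following notion of symmetry is that of \cite{bis,bdg}.

\begin{defin}
$\Op(A)$ is the convex set of families $\phi$ of normal unital completely positive maps
$A(I)\to A(I)$, indexed by the intervals of $S^1$, which are compatible with inclusions,
preserve $\omega$, and fix $\Vir(I)$ pointwise.
\end{defin}

Each $\beta_g$ lies in $\Op(A)$. If $(\rho,W)$ is a Stinespring dilation of
$\sigma_I\circ\phi$, and $x$ belongs to a $*$-algebra fixed pointwise by $\phi$, then
$\rho(x)W=W\sigma_I(x)$. We use this multiplicativity repeatedly.

\begin{lemma}\label{l-op}
Let $\phi\in\Op(A)$.

(i) $\phi$ commutes with $\Ad U(\gamma)$ and with $\Ad\cJ$.

(ii) Let $\sigma$ be a soliton and $(\rho,W)$ a Stinespring dilation of $\sigma_K\circ\phi$. If
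$\|\sigma_K(x)v\|\le M\|x\Omega\|$ for all $x\in A(K)$, then $\|\rho(x)Wv\|\le M\|x\Omega\|$.
The closed span of $\rho(A(I))WH_\sigma$ is the same for all $I\subset K$.
\end{lemma}

\prf (i) The first claim holds because $\phi$ is a $\Vir$-bimodule map. The contraction
$x\Omega\mapsto\phi(x)\Omega$ therefore commutes with $\Delta$. As $\phi$ preserves adjoints,
it also commutes with $\cJ\Delta^{1/2}$, thus with $\cJ$. Since $\Omega$ is separating, the
second claim follows.

(ii) We have $\|\rho(x)Wv\|=\|\sigma_K(\phi(x^*x)^{1/2})v\|\le M\omega(x^*x)^{1/2}$. The last
claim follows since such vectors $v$ are dense in $H_\sigma$ and $A(I)\Omega$ is dense in
$H_0$. \qed

\begin{defin}\label{d-twist}
A soliton $\sigma$ is $\phi$-twisted if for some interval $L$ there is an isometry
$W:H_0\to H_\sigma$ such that
\[ \sigma_L(x)W=Wx,\qquad W^*\sigma_{L+2\pi}(x)W=\phi(x)\qquad\forall x\in A(L), \]
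and $\sigma_{L+2\pi}(A(L))WH_0$ spans a dense subspace of $H_\sigma$.
\end{defin}

Thus one turn around the circle replaces the identity by the minimal dilation of $\phi$.
By covariance the condition then holds for every $L$.

\begin{lemma}\label{l-twist}
(i) A soliton is $\beta_g$-twisted iff it is a $g$-twisted representation.

(ii) If $\phi$ fixes a subnet $B$ pointwise, a $\phi$-twisted soliton restricts to an ordinary
representation of $B$.
\end{lemma}

\prf (i) The isometry of a minimal dilation of $\beta_g$ is unitary, whence
$\sigma_{L+2\pi}=\sigma_L\circ\beta_g$. Conversely, take any unitary $W\in\cB_\sigma(L^+)$.

(ii) Given $I$, choose $K$ to its left, disjoint from it, and $L\supset K\cup I$. For
$b\in B(I)$ we have $\sigma_I(b)W=Wb=\sigma_{I+2\pi}(b)W$. Both $\sigma_I(b)$ and
$\sigma_{I+2\pi}(b)$ commute with $\sigma_{K+2\pi}(A(K))$, for which $WH_0$ is cyclic by Lemma
\ref{l-op}(ii). So they coincide. \qed

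\subsection{Fusion and dilation}

Suppose we are given Hilbert spaces $H^I$ and, for $I\subset K$, unitaries $H^I\to H^K$
compatible with composition. The spaces belonging to the intervals around a given point are
then canonically identified, and we get a flat bundle over $\R$. Such a bundle is trivial.
So all the $H^I$ can be identified with one Hilbert space, in such a way that the connecting
unitaries become the identity. Both constructions below use this.

\begin{defprop}\label{p-fus}
For solitons $\rho,\sigma$ there are a soliton $\rho\sigma$ and operators
$R_I(\xi):H_\rho\to H_{\rho\sigma}$, linear in $\xi\in\cB_\sigma(I)$, unchanged when $I$ is
enlarged, and unitary when $\xi$ is, such that
\begin{eqnarray}
 R_I(\xi)^*R_I(\zeta)&=&\rho_I(\xi^*\zeta),\label{e-f1}\\
 U_{\rho\sigma}(\gamma)R_I(\xi)&=&R_{\gamma I}(\gamma\cdot\xi)\,U_\rho(\gamma)
 \qquad(\gamma\in\cM).\label{e-f2}
\end{eqnarray}
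If $\sigma$ is $g$-twisted, $\ol I\subset L^+$ and $x\in A(L)$, then
\begin{equation}\label{e-f3}
\begin{array}{rcl}
 (\rho\sigma)_L(x)R_I(\xi)&=&R_I(\xi)\rho_L(x),\\
 (\rho\sigma)_{L+2\pi}(x)R_I(\xi)&=&R_I(\xi)\rho_{L+2\pi}(\beta_g(x)).
\end{array}
\end{equation}
In particular, if $\rho$ is $k$-twisted then $\rho\sigma$ is $kg$-twisted.
\end{defprop}

\prf Let $H^I$ be the Hausdorff completion of $\cB_\sigma(I)\otimes H_\rho$ for the form
$\langle\xi\otimes v,\zeta\otimes w\rangle=\langle v,\rho_I(\xi^*\zeta)w\rangle$, and put
$R_I(\xi)v=\xi\otimes v$. Then $R_I(\xi x)=R_I(\xi)\rho_I(x)$ for $x\in A(I)$. For a unitary
$u\in\cB_\sigma(I)$ we have $\cB_\sigma(I)=uA(I)$, so $R_I(u)$ is unitary. Hence the natural
maps $H^I\to H^K$ are unitary, and we obtain a single space $H_{\rho\sigma}$. The formula
\[ (\rho\sigma)_I(x)R_I(\xi)=R_I(\sigma_I(x)\xi) \]
defines the normal representation $\Ad R_I(u)\circ\rho_I\circ\Ad u^*\circ\sigma_I$, compatibly
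with inclusions.

We have $\sigma_L(x)\xi=\xi x$, and $\sigma_{L+2\pi}(x)\xi=\xi\beta_g(x)$ in the twisted case.
Computing in intervals containing $L\cup I$ and $I\cup(L+2\pi)$, respectively, gives
(\ref{e-f3}). For arbitrary $\sigma$ and $x\in\Vir(L)$ the same computation applies with
$\beta_g$ omitted. Thus $\rho\sigma$ is a soliton.

By covariance and (\ref{e-f1}), the prescription
$R_I(\xi)v\mapsto R_{\gamma I}(\gamma\cdot\xi)U_\rho(\gamma)v$ defines a projective
representation of $\cD$, independent of $I$. If $\gamma$ is supported in $I$, the right hand
side is $R_I(\sigma_I(U(\gamma))\xi)v=(\rho\sigma)_I(U(\gamma))R_I(\xi)v$ up to a phase. So this
representation is $U_{\rho\sigma}$. Uniqueness of the lift on $\cM$ gives (\ref{e-f2}). \qed

By (\ref{e-f1}) and normality, $\xi\mapsto R_I(\xi)$ is contractive, and it is strongly continuous
on bounded sets.

\begin{prop}\label{p-dil}
Let $\sigma$ be a soliton and $\phi\in\Op(A)$. There are a soliton $\rho$ and an isometry
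$W:H_\sigma\to H_\rho$ such that $(\rho_I,W)$ is a minimal Stinespring dilation of
$\sigma_I\circ\phi$ for every $I$. Moreover:

(i) If $x,y\in A(I)$ lie in a $*$-algebra fixed pointwise by $\phi$ and
$\sigma_I(x)=\sigma_{I+2\pi}(y)$, then $\rho_I(x)=\rho_{I+2\pi}(y)$.

(ii) $W$ intertwines the representations of $\cM$ and maps $I$-bounded vectors to $I$-bounded
vectors.
\end{prop}

\prf Let $H^I$ be the space of the minimal dilation of $\sigma_I\circ\phi$. The canonical
isometries $H^I\to H^K$ are onto by Lemma \ref{l-op}(ii). This gives $H_\rho$, $W$ and the
compatible family $\rho_I$.

For (i), choose $K$ with $\ol K\subset I^+$. Both $\rho_I(x)$ and $\rho_{I+2\pi}(y)$ commute with
$\rho_K(A(K))$, and they agree on the cyclic subspace $WH_\sigma$. So they are equal. Taking
$x=y\in\Vir(I)$ shows that $\rho$ is a soliton. Since $W$ intertwines the actions of $\Vir$,
(ii) follows from \ref{facts} and Lemma \ref{l-op}(ii). \qed

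\section{The Parallelogram Inequality}\label{s-par}

\subsection{Symmetric vectors}

Fix a soliton $\sigma$ and a number $a\ge0$, and put $Z=e^{-i\pi(L_0^\sigma-a)}$. Then
$Z\Delta Z^{-1}=\Delta^{-1}$.

\begin{defin}
An element $\xi\in\cB_\sigma(P)$ is $a$-symmetric if $\xi\Omega\in D(\Delta^{1/4})$ and
$\Delta^{1/4}\xi\Omega$ is fixed by $Z$. The number $a$ is an admissible weight of $\sigma$ if
there is such a $\xi$ for which $\Delta^{1/4}\xi\Omega$ is not orthogonal to $\ker(L_0^\sigma-a)$.
\end{defin}

For $a$-symmetric $\xi$ we have $Z^2\xi\Omega=\xi\Omega$ and $Z\xi\Omega=\Delta^{1/2}\xi\Omega$.
Hence the operators
\[ \xi'=Z\xi e^{i\pi L_0}\in\cB_\sigma(P^-),\qquad \xi''=Z^{-2}\xi'\in\cB_\sigma(P^+) \]
satisfy $\xi'\Omega=\xi''\Omega=\Delta^{1/2}\xi\Omega$. By Lemma \ref{l-bdl}(i),
$\kappa_s\cdot\xi$ is again $a$-symmetric for $s\ge0$.

\begin{prop}\label{p-adm}
If $\sigma$ is a $g$-twisted representation, every eigenvalue $a$ of $L_0^\sigma$ is an
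admissible weight.
\end{prop}

\prf Let $\mathcal E$ be the space of $P$-bounded vectors $v\in D(\Delta^{1/2})$ such that
$\Delta^{1/2}v$ is $P^+$-bounded. We first show that $\mathcal E$ is dense.

Let $N=\sigma_{P^-}(A(P^-))'$. The group $\Delta^{-it}$ implements the modular group of the
vacuum state $\omega'$ on $N'$. By Connes' theorem on spatial derivatives \cite[Theorem 13]{con}
there is a normal faithful semifinite weight $\psi$ on $N$ with $d\psi/d\omega'=\Delta$. Its
modular group is $\Ad\Delta^{it}$. If $\xi\in\cB_\sigma(P)$ and $\psi(\xi\xi^*)<\infty$, then
$\xi\Omega\in D(\Delta^{1/2})$ and $\|\Delta^{1/2}\xi\Omega\|^2=\psi(\xi\xi^*)$. The modular group
of $\psi$ restricts to that of $\omega$ on $\sigma_P(A(P))\subset N$. By Haagerup's theorem
\cite[Theorem 5.1]{haa}, $\psi=\omega\circ E$ for a normal faithful semifinite operator valued
weight $E$ from $N$ to this subalgebra.

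Take a unitary $u\in\cB_\sigma(P)$ and $y\in N$ with $M^2=\|E(y^*y)\|<\infty$. Such $y$ are weakly
dense in $N$, so the $P$-bounded vectors $v=y^*u\Omega$ are dense in $H_\sigma$. For $x\in A(P)$,
\[ \|\Delta^{1/2}\sigma_P(x)v\|^2=\psi(\sigma_P(x)y^*y\,\sigma_P(x)^*)\le M^2\|x^*\Omega\|^2. \]
If $x$ is entire for the modular group and $x_1=\Delta^{1/2}x\Delta^{-1/2}$, this reads
$\|\sigma_P(x_1)\Delta^{1/2}v\|\le M\|x_1\Omega\|$. By Kaplansky's density theorem it holds for all
$x_1\in A(P)$. Thus $v\in\mathcal E$.

Being dense and invariant under $\Delta^{it}$, $\mathcal E$ is a core for $\Delta^{1/4}$. Given
$e\neq0$ with $L_0e=ae$, we can therefore choose $v\in\mathcal E$ with
$\langle e,\Delta^{1/4}v\rangle\ne0$. Since $\sigma$ is $g$-twisted and $\beta_g$ preserves
$\omega$, the $I$-bounded and the $(I+2\pi)$-bounded vectors coincide, with equal bounds. So
$Z^2$ preserves $\mathcal E$ and both bounds. The vectors with a given bound form a closed convex
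set, and $Z^2$ commutes with $\Delta$. By the mean ergodic theorem, $w=Qv$ lies in $\mathcal E$,
where $Q$ is the projection onto the fixed vectors of $Z^2$. Now $w+Z\Delta^{1/2}w$ is
$P$-bounded, and
\[ \Delta^{1/4}(w+Z\Delta^{1/2}w)=(1+Z)Q\Delta^{1/4}v. \]
This vector is fixed by $Z$, and its inner product with $e$ is
$2\langle e,\Delta^{1/4}v\rangle\neq0$. \qed

In the coordinate $\log\tan(\theta/2)$ on $P$, the map $\delta_t$ is the translation by $t$. For
$\ell>0$ let $I_\ell\subset P$ be the interval corresponding to $(-\ell,\ell)$. Put
\[ \ve(\ell)=\tanh(\ell/2),\qquad k_\ell=\kappa_s\ \mbox{ with }\ e^{-s}=\ve(\ell). \]
Then $k_\ell P=I_\ell$ and $I_\ell-\pi=rI_\ell$. Let $K_\ell$ be the convex hull of
$rI_\ell\cup I_\ell$. It is an interval, and $rK_\ell=K_\ell$.

\begin{lemma}\label{l-conj}
Let $\xi\in\cB_\sigma(P)$ be $a$-symmetric. Then $\ol\xi=C\xi''\cJ\in\cB_{\ol\sigma}(P)$ is
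$a$-symmetric, $\Delta^{1/4}\ol\xi\Omega=C\Delta^{1/4}\xi\Omega$, and
$\ol{k_\ell\cdot\xi}=k_\ell\cdot\ol\xi$. If $\xi\in\cB_\sigma(I_\ell)$, then
$X=(\xi')^*\xi\in A(K_\ell)$ satisfies
\[ (\ol\xi{}')^*\,\ol\xi=X^*. \]
\end{lemma}

\prf Since $\xi''$ intertwines $\sigma_P$, we have $\ol\xi\in\cB_{\ol\sigma}(P)$. With
$v=\xi\Omega$ we have $\ol\xi\Omega=C\Delta^{1/2}v$, so
$\Delta^{1/4}\ol\xi\Omega=C\Delta^{1/4}v$. This vector is fixed by the operator $CZ^{-1}C^{-1}$
that plays the r\^ole of $Z$ for $\ol\sigma$. The statement on $k_\ell$ follows by comparing these
vectors, using Lemma \ref{l-bdl}(i).

From the definitions, $\ol\xi{}'=CZ^{-2}\xi\cJ$, whence
$(\ol\xi{}')^*\ol\xi=\cJ X^*\cJ$. It remains to prove $\cJ X\cJ=X$. As $Z^2v=v$, we have for
$x\in A(P)$
\[ \langle x\Omega,X\Omega\rangle=\langle\xi''x\Omega,v\rangle
   =\langle\sigma_P(x)\Delta^{1/2}v,v\rangle. \]
For entire $x$ we have $\cJ x\Omega=\Delta^{1/2}x^*\Delta^{-1/2}\Omega$, and therefore
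\[ \langle\cJ X\Omega,x\Omega\rangle=\langle\cJ x\Omega,X\Omega\rangle
 =\langle\Delta^{1/2}\sigma_P(x^*)v,v\rangle=\langle v,\sigma_P(x)\Delta^{1/2}v\rangle
 =\langle X\Omega,x\Omega\rangle. \]
Thus $\cJ X\cJ\Omega=X\Omega$. Both operators lie in $A(K_\ell)$, for which $\Omega$ is
separating. \qed

\subsection{The four-point function}

Let $\rho$ be a second soliton, and let $w\in H_\rho$ be $L^+$-bounded with bound $M$, where
$L\supset P$. For $\zeta\in\cB_\sigma(L)$ we have
$\|R_L(\zeta)w\|=\|\rho_L(|\zeta|)w\|\le M\|\zeta\Omega\|$. So there is an operator
$\Lambda(w):H_\sigma\to H_{\rho\sigma}$ of norm at most $M$ with
\begin{equation}\label{e-lambda}
 \Lambda(w)\zeta\Omega=R_L(\zeta)w\qquad\forall\zeta\in\cB_\sigma(L).
\end{equation}
It does not depend on $L$, since $\cB_\sigma(P)\Omega$ is dense.

\begin{lemma}\label{l-delta}
Let $\xi\in\cB_\sigma(P)$ with $\xi\Omega\in D(\Delta^{1/2})$, and let $u\in H_\rho$ be in
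$D(\Delta^{1/2})$ with $w=\Delta^{1/2}u$ $P^+$-bounded. Then $R_P(\xi)u\in D(\Delta^{1/2})$ and
\[ \Delta^{1/2}R_P(\xi)u=\Lambda(w)\Delta^{1/2}\xi\Omega. \]
\end{lemma}

\prf Put $\xi_n(z)=\sqrt{n/\pi}\int e^{-n(t-z)^2}\,\delta_t\cdot\xi\;dt\in\cB_\sigma(P)$ and
$\xi_n=\xi_n(0)$. The function $z\mapsto R_P(\xi_n(z))U(\delta_z)u$ is bounded and continuous for
$0\le\mathrm{Im}\,z\le\pi$ and holomorphic in the interior. By (\ref{e-f2}) it equals
$U(\delta_t)R_P(\xi_n)u$ for real $z=t$. Hence $R_P(\xi_n)u\in D(\Delta^{1/2})$ and
\[ \Delta^{1/2}R_P(\xi_n)u=R_P(\xi_n(i\pi))w=\Lambda(w)\Delta^{1/2}\xi_n\Omega. \]
As $n\to\infty$, $\xi_n\to\xi$ strongly and boundedly, and
$\Delta^{1/2}\xi_n\Omega\to\Delta^{1/2}\xi\Omega$. The claim follows since $\Delta^{1/2}$ is
closed. \qed

\begin{lemma}\label{l-max}
Let $F$ be bounded and continuous for $0\le\mathrm{Im}\,z\le\pi$ and holomorphic in the interior,
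with $F(t+i\pi)=\ol{F(t)}$ for $t\in\R$. Let $t_0>0$, and assume that $F(t)$ is real and
$|F(-t)|\le F(t)$ for all $t>t_0$. Then
\[ \sup_{t>t_0}F(t)\le\max_{|t|\le t_0}|F(t)|. \]
\end{lemma}

\prf Call the two sides $S$ and $m$. As a function of $\lambda=e^{-z}$, $F$ is holomorphic in the
lower half plane and real for real $\lambda$ with $0<|\lambda|<e^{-t_0}$. By Schwarz reflection it
extends to a bounded holomorphic function on
\[ D=\mathbb C\setminus\{\lambda\in\R\ |\ |\lambda|\ge e^{-t_0}\}, \]
the singularity at $0$ being removable. On the slits $|F|$ takes the values $|F(t)|$ with
$t\le t_0$, which are at most $\max(m,S)$. By the Phragm\'en--Lindel\"of principle,
$|F|\le\max(m,S)$ on $D$. Suppose $S>m$. Then the maximum $S$ of $|F|$ on $[0,e^{-t_0}]$ is not
attained at the right endpoint, so it is attained in $D$. Thus $F$ is constant, contradicting
$S>m$. \qed

\begin{prop}\label{p-key}
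Let $\xi\in\cB_\sigma(I_\ell)$ be $a$-symmetric and $\eta\in\cB_\rho(I_\ell)$ be $b$-symmetric.
Put
\[ z_t=\Delta^{1/4}R_P(\xi)U(\delta_t)\eta\Omega\in H_{\rho\sigma},\qquad
   \tilde z_t=\Delta^{1/4}R_P(\ol\xi)U(\delta_t)\eta\Omega\in H_{\rho\ol\sigma}. \]
Then
\[ \|\Delta^{1/4}\xi\Omega\|^2\,\|\Delta^{1/4}\eta\Omega\|^2\ \le\
   \sup_{|t|\le2\ell}\|z_t\|\cdot\sup_{|t|\le2\ell}\|\tilde z_t\|. \]
\end{prop}

\prf The vectors $v_t=R_P(\xi)U(\delta_t)\eta\Omega$ lie in $D(\Delta^{1/2})$ by Lemma
\ref{l-delta}, so $z_t$ is defined, and likewise $\tilde z_t$. Write $K=K_\ell$ and
$X=(\xi')^*\xi$. The function
\[ f(z)=\langle U(\delta_{\bar z})\eta'\Omega,\ \rho_K(X)\,U(\delta_z)\eta\Omega\rangle,
   \qquad 0\le\mathrm{Im}\,z\le\pi, \]
is bounded, continuous, and holomorphic in the interior. Define $\tilde f$ in the same way from
$\ol\xi$. By Lemma \ref{l-conj} this amounts to replacing $X$ by $X^*$. Since
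$\eta'\Omega=\Delta^{1/2}\eta\Omega$, we obtain
\begin{equation}\label{e-cross}
 f(t+i\pi)=\ol{\tilde f(t)},\qquad \tilde f(t+i\pi)=\ol{f(t)}.
\end{equation}

Let $Z=e^{-i\pi(L_0-a-b)}$ on $H_{\rho\sigma}$. Applying (\ref{e-f2}) to the rotation by $-\pi$
gives
\[ Zv_{-t}=R_{rI_\ell}(\xi')\,U(\delta_t)\eta'\Omega. \]
By (\ref{e-f1}), therefore,
\begin{equation}\label{e-cs}
 f(t)=\langle Zv_{-t},v_t\rangle=\langle Zz_{-t},z_t\rangle,\qquad
 |f(t)|\le\|z_t\|\,\|z_{-t}\|\qquad\forall t\in\R.
\end{equation}

Now let $t>2\ell$, so that $\delta_tI_\ell=(p,q)$ lies to the right of $I_\ell$. The vector
$w=U(\delta_t)\eta'\Omega$ equals $(\delta_t\cdot\eta'')\Omega$, and
$\delta_t\cdot\eta''\in\cB_\rho((2\pi-q,2\pi-p))$. So $w$ is $L^+$-bounded for $L=(-p,2\pi-q)$, and
this interval contains both $P$ and $rI_\ell$. By (\ref{e-lambda}) and Lemma \ref{l-delta},
\[ Zv_{-t}=R_L(\xi')w=\Lambda(w)\xi'\Omega=\Delta^{1/2}v_t. \]
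Hence $Zz_{-t}=z_t$, and (\ref{e-cs}) yields
\begin{equation}\label{e-pos}
 f(t)=\|z_t\|^2=\|z_t\|\,\|z_{-t}\|\ge|f(-t)|\qquad(t>2\ell).
\end{equation}
For these $t$ we also have $K\subset(\delta_tI_\ell)^-$, so
$\rho_K(X)(\delta_t\cdot\eta)=(\delta_t\cdot\eta)X$. By \ref{facts}.2, as $t\to\infty$,
\[ f(t)=\langle\eta'\Omega,\eta\,U(\delta_{-t})X\Omega\rangle\ \longrightarrow\
 \langle\eta'\Omega,\eta\Omega\rangle\langle\Omega,X\Omega\rangle
 =\|\Delta^{1/4}\eta\Omega\|^2\|\Delta^{1/4}\xi\Omega\|^2. \]
The same arguments apply to $\tilde f$, which has the same limit. By (\ref{e-cross}) and
(\ref{e-pos}), $F=f\tilde f$ satisfies the hypotheses of Lemma \ref{l-max} with $t_0=2\ell$. We
estimate $\max_{|t|\le2\ell}|F(t)|$ by (\ref{e-cs}) and take square roots. \qed

\subsection{The inequality $h(\rho\sigma)+h(\rho\ol\sigma)\le2a+2b$}

\begin{theorem}\label{t-par}
Let $a$ and $b$ be admissible weights of solitons $\sigma$ and $\rho$, for instance eigenvalues of
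$L_0$ in twisted representations. Then
\[ h(\rho\sigma)+h(\rho\ol\sigma)\le2a+2b. \]
If equality holds, then $h(\rho\sigma)$ and $h(\rho\ol\sigma)$ are eigenvalues of the respective
Hamiltonians.
\end{theorem}

\prf Choose $\xi,\eta$ as in the definition of admissibility. We apply Proposition \ref{p-key} to
$k_\ell\cdot\xi$ and $k_\ell\cdot\eta$, for $0<\ell\le1$, and let $\ell\to0$. By Lemma
\ref{l-bdl}(i), $\Delta^{1/4}(k_\ell\cdot\xi)\Omega=\ve(\ell)^{L_0}\Delta^{1/4}\xi\Omega$, and
similarly for $\eta$. So the left hand side is at least $c_1\ve(\ell)^{2a+2b}$, with $c_1>0$
independent of $\ell$.

For $|t|\le2\ell$ put $\gamma_1=k_{4\ell}^{-1}k_\ell$ and $\gamma_2=k_{4\ell}^{-1}\delta_tk_\ell$.
Then $\ol{\gamma_iP}\subset P$. In the coordinate $\tan(\theta/2-\pi/4)$, in which $P=(-1,1)$, the
map $\gamma_2$ sends $-1,0,1$ to
\[ \frac{\ve(t-\ell)}{\ve(4\ell)},\qquad\frac{\ve(t)}{\ve(4\ell)},\qquad
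   \frac{\ve(t+\ell)}{\ve(4\ell)}, \]
and $\gamma_1$ is the case $t=0$. These three points stay uniformly apart. Hence
$\gamma_1,\gamma_2$ remain in a compact subset of $\cM$, and the vectors
\[ y=R_P(\gamma_1\cdot\xi)\,U(\gamma_2)\eta\Omega \]
form a relatively compact set $Y\subset H_{\rho\sigma}$.

By Lemma \ref{l-bdl}(ii), $\Delta^{1/2}U(\gamma_2)\eta\Omega=U(r\gamma_2r)\eta''\Omega$. This
vector is $P^+$-bounded with bound $\|\eta\|$, because $r\gamma_2rP^+\subset P^+$. Also
$\|\Delta^{1/2}U(\gamma_1)\xi\Omega\|=\|\xi'\Omega\|$. Lemma \ref{l-delta} now gives
$\|\Delta^{1/2}y\|\le\|\eta\|\,\|\xi'\Omega\|$ for all $y\in Y$. In view of
$\|\Delta^{1/4}v\|^2\le\|v\|\,\|\Delta^{1/2}v\|$, the set $\Delta^{1/4}Y$ is relatively compact as
well.

By (\ref{e-f2}) and Lemma \ref{l-bdl}(i),
\[ z_t=\Delta^{1/4}U(k_{4\ell})y=\ve(4\ell)^{L_0}\Delta^{1/4}y. \]
Thus $\sup_{|t|\le2\ell}\|z_t\|=O(\ve(4\ell)^{h(\rho\sigma)})$. If $h(\rho\sigma)$ is not an
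eigenvalue, the contractions $\ve(4\ell)^{L_0-h(\rho\sigma)}$ tend strongly to zero, uniformly on
$\Delta^{1/4}Y$, and $O$ can be replaced by $o$. The same holds for $\tilde z_t$ and
$\rho\ol\sigma$. Since $\ve(4\ell)/\ve(\ell)\to4$, we arrive at
\[ c_1\,\ve(\ell)^{2a+2b}=O\big(\ve(\ell)^{h(\rho\sigma)+h(\rho\ol\sigma)}\big), \]
with $o$ in place of $O$ unless both infima are eigenvalues. Both claims follow. \qed

\begin{coro}\label{c-par}
For at least one of $\rho\sigma$ and $\rho\ol\sigma$, the spectral projection of $L_0$ for
$[0,a+b]$ is non-zero.
\end{coro}

\prf Either one of the two infima is less than $a+b$, or both equal $a+b$ and are eigenvalues.
\qed

\section{Twisted Sectors of Low Energy}\label{s-low}

\subsection{General theory}

\begin{noname}\label{flip}
We recall the flip sector of \cite{lx}. Let $D_I:A(I)\to A(I/2)$ be the restriction of
$\Ad U(\gamma)$, where $\gamma\in\cD$ satisfies $\gamma(\theta)=\theta/2$ on $I$. It does not
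depend on the choice of $\gamma$, and $D_{I+4\pi}=D_I$. The images of $I/2$ and $I/2+\pi$ in $S^1$
have disjoint closures. By the split property,
\[ \nu_I(x\otimes y)=D_I(x)\,D_{I+2\pi}(y) \]
defines a normal representation of $A(I)\otimes A(I)$ on $H_0$. Thus $\nu$ is a representation of
$A\otimes A$ twisted by the flip $s$.

Projectively, $U_\nu(\gamma)=U(\gamma^{(2)})$ with $\gamma^{(2)}(\theta)=\gamma(2\theta)/2$, as one
sees for $\gamma$ supported in an interval. The M\"obius generators of $\nu$ are therefore
$\frac12L_{\pm2}$ and
\[ L_0^\nu=\tfrac12\left[\tfrac12L_2,\tfrac12L_{-2}\right]=\tfrac12L_0+\frac c{16}, \]
cf.\ \cite[Section 2]{lx}. In particular $c/16$ is an eigenvalue of $L_0^\nu$.
\end{noname}

\begin{theorem}\label{t-main}
Let $A$ be a conformal net of central charge $c$ and let $\phi\in\Op(A)$. There is a
$\phi$-twisted soliton $\sigma$ such that the spectral projection of $L_0^\sigma$ for $[0,c/16]$ is
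non-zero.
\end{theorem}

\prf Apply Proposition \ref{p-dil} to $\nu$ and $\phi\otimes\id\in\Op(A\otimes A)$, obtaining
$\rho$ and $W$. By Proposition \ref{p-adm}, $c/16$ is an admissible weight of $\nu$. By Proposition
\ref{p-dil}(ii), it is also one of $\rho$. By Corollary \ref{c-par}, one of $\rho\nu$ and
$\rho\ol\nu$, call it $\tau$, has a non-zero spectral projection for $[0,c/8]$. Put
\[ \tau^1_I(x)=\tau_I(x\otimes1),\qquad\tau^2_I(x)=\tau_I(1\otimes x). \]

Both $\nu$ and $\ol\nu$ are $s$-twisted. Given $L$, (\ref{e-f3}) therefore provides a unitary
$R:H_\rho\to H_\tau$ with $\tau_L=\Ad R\circ\rho_L$ and
$\tau_{L+2\pi}=\Ad R\circ\rho_{L+2\pi}\circ s$. That is,
\begin{equation}\label{e-tau}
\begin{array}{ll}
 \tau^1_L(x)=R\rho_L(x\otimes1)R^*,\quad&\tau^1_{L+2\pi}(x)=R\rho_{L+2\pi}(1\otimes x)R^*,\\
 \tau^2_L(x)=R\rho_L(1\otimes x)R^*,&\tau^2_{L+2\pi}(x)=R\rho_{L+2\pi}(x\otimes1)R^*.
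\end{array}
\end{equation}
As $\phi\otimes\id$ fixes $\Vir\otimes\Vir$, Proposition \ref{p-dil}(i) shows that the two entries
of each row agree for $x\in\Vir(L)$. So $\tau^1$ and $\tau^2$ are solitons of $A$.

We determine their twists. For every interval $I$ we have
\[ \rho_I(1\otimes x)W=WD_{I+2\pi}(x),\qquad W^*\rho_I(x\otimes1)W=D_I(\phi(x)). \]
By the first relation and minimality, $WH_0$ is cyclic for $\rho_I(A(I)\otimes1)$. Write
$D_L=\Ad u_1$ and $D_{L+2\pi}=\Ad u_2$ with unitaries $u_i$, and put $W_i=RWu_i$. By (\ref{e-tau}),
\[ \tau^2_L(x)W_2=W_2x,\qquad W_2^*\tau^2_{L+2\pi}(x)W_2=\phi(x), \]
and this dilation is minimal. Thus $\tau^2$ is $\phi$-twisted. The isometry $W_1$ has the same
properties for $\tau^1$, with $L$ and $L+2\pi$ interchanged. Conjugation reverses the order of
intervals, and $\phi$ commutes with $\Ad\cJ$. Hence $\ol{\tau^1}$ satisfies Definition
\ref{d-twist} for the interval $r(L+2\pi)$ and the isometry $CW_1\cJ$, so it is $\phi$-twisted too.

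The restrictions of $\tau^1$ and $\tau^2$ to $\Vir$ commute, since two short intervals lie in a
common one after a shift by a multiple of $2\pi$. For $\gamma$ supported in an interval we have
$U_\tau(\gamma)=U_{\tau^1}(\gamma)U_{\tau^2}(\gamma)$ projectively. By uniqueness of the lift this
holds exactly on $\cM$. Thus $L_0^\tau=L_0^{\tau^1}+L_0^{\tau^2}$ is a sum of two strongly commuting
positive operators. At least one of them has a non-zero spectral projection for $[0,c/16]$. We take
$\sigma=\ol{\tau^1}$ or $\sigma=\tau^2$ accordingly. \qed

\subsection{Orbifolds and extensions}

The next lemma adapts the disintegration argument in the appendix of \cite{klm}.

\begin{lemma}\label{l-dis}
A $g$-twisted representation $\sigma$ is a direct integral of irreducible $g$-twisted
representations $\sigma^x$, and $L_0^\sigma$ is the direct integral of their Hamiltonians. If $g$
has finite order, $h(\sigma^x)$ is an eigenvalue.
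\end{lemma}

\prf For each of the countably many pairs $\ol I\subset K$ with endpoints in $2\pi\mathbb Q$, choose
a type I factor $A(I)\subset F\subset A(K)$. The images under $\sigma_K$ of the compact operators
of these factors generate a separable $C^*$-algebra with the same commutant as $\sigma$. Decompose
its action into irreducibles. On almost every fibre the compact operators of each $F$ act
non-degenerately, so their action extends normally to $F$. These extensions decompose
$\sigma_K|_F$, and we restrict them to $A(I)$. Compatibility with inclusions and the twist
relation are identities between normal maps. They can be tested on countable sets, so they hold
almost everywhere. This gives the $\sigma^x$.

By \ref{facts}, $e^{i\alpha L_0}$ is the same word in local operators for $\sigma$ and for each
$\sigma^x$, which proves the claim on Hamiltonians. If $g^n=e$, then $e^{2\pi inL_0}$ commutes with
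$\sigma^x$ by covariance and is therefore a scalar. So the spectrum of $L_0$ is discrete. \qed

\begin{theorem}\label{t-aut}
Let $A$ be a conformal net of central charge $c$.

(i) Every automorphism $g$ has an irreducible $g$-twisted representation $\sigma$ with
$h(\sigma)\le c/16$.

(ii) Let $h(g)\in[0,c/16]$ be the infimum of $h(\sigma)$ over all $g$-twisted representations. If
$g$ and $k$ have finite order, then
\[ h(gk)+h(gk^{-1})\le2h(g)+2h(k). \]
\end{theorem}

\prf (i) Combine Theorem \ref{t-main}, Lemma \ref{l-twist}(i) and Lemma \ref{l-dis}. The spectral
projection for $[0,c/16]$ is non-zero on a set of fibres of positive measure.

(ii) By Lemma \ref{l-dis}, $h(g)$ and $h(k)$ are infima of eigenvalues occurring in $g$-twisted
representations $\rho$ and $k$-twisted representations $\sigma$. Now apply Theorem \ref{t-par},
noting that $\rho\sigma$ is $gk$-twisted and $\rho\ol\sigma$ is $gk^{-1}$-twisted. \qed

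\begin{lemma}\label{l-ker}
Let $\sigma$ be a $\phi$-twisted soliton with $\ker L_0^\sigma\ne0$. Then $\sigma$ contains the
vacuum representation of $A$, and $\phi-\epsilon\,\id$ is completely positive for some
$\epsilon\in(0,1)$.
\end{lemma}

\prf A unit vector $v\in\ker L_0$ is $\cM$-invariant by positivity of the energy. For $x\in A(P)$,
$\Ad U(\delta_t)(x)$ tends weakly to $\omega(x)$ by \ref{facts}.2. Hence
$\langle v,\sigma_I(\cdot)v\rangle=\omega$ for $I=P$, and by covariance for all $I$. So
$W_0x\Omega=\sigma_I(x)v$ defines an isometry. It is independent of $I$ by the Reeh--Schlieder
property, and thus $\sigma_I(x)W_0=W_0x$ for all $I$.

With $L,W$ as in Definition \ref{d-twist}, $y=W_0^*W$ lies in $A(L)'$, and $y\ne0$ by cyclicity.
The map
\[ x\mapsto W^*(1-W_0W_0^*)\sigma_{L+2\pi}(x)W=\phi(x)-y^*y\,x \]
is completely positive on $A(L)$. Since $A(L)'$ is a type III factor, it contains an isometry $w$
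with $w^*y^*yw\ge\epsilon$ for some $\epsilon\in(0,1)$. Compressing by $w$ shows that
$\phi-\epsilon\,\id$ is completely positive on $A(L)$, and by covariance on every local algebra.
\qed

We call $A$ a {\it conformal extension} of $B$ if $B$ is a covariant subnet of $A$ containing
$\Vir$. Then $B$, on its own vacuum space, is a conformal net with the same central charge. The
index may be infinite.

\begin{coro}\label{c-ext}
If a conformal net $B$ of central charge $c$ has a proper conformal extension, then $B$ has an
irreducible representation $\lambda$ with $0<h(\lambda)\le c/16$.
\end{coro}

\prf Let $A$ be the extension, and consider the convex set of those $\phi\in\Op(A)$ that fix $B$
pointwise. It is compact for pointwise weak convergence, since a positive map preserving the
faithful normal state $\omega$ is normal. It contains the vacuum preserving conditional expectation
onto $B$, which exists by Takesaki's theorem and is not the identity. By the Krein--Milman theorem
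the set has an extreme point $\phi\ne\id$.

Let $\sigma$ be as in Theorem \ref{t-main}. Then $\ker L_0^\sigma=0$. Otherwise Lemma \ref{l-ker}
would give $\phi=\epsilon\,\id+(1-\epsilon)\psi$ with $\psi$ in the same convex set, contradicting
extremality. By Lemma \ref{l-twist}(ii), $\sigma$ restricts to a representation of $B$, with the
same Hamiltonian. Decompose it by Lemma \ref{l-dis}. In almost every fibre the lowest energy is a
non-zero eigenvalue, and on a set of positive measure it is at most $c/16$. \qed

\subsection{Some observations on optimality}

\begin{prop}
For every positive integer $c$ there are a completely rational net of central charge $c$ and an
involution $g$ with $h(g)=c/16$. For $c\in8\Z$ the net can be taken holomorphic. The constant in
Corollary \ref{c-ext} is optimal as well.
\end{prop}

\prf For an even positive definite lattice $\Gamma$, the net $A_\Gamma$ is completely rational, with
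central charge $\mathrm{rank}\,\Gamma$. Its irreducible representations correspond to the cosets in
$\Gamma^*/\Gamma$, the lowest weight being half the minimal squared length in the coset \cite{dx}.
If $\Gamma_0\subset\Gamma$ has index two, $A_{\Gamma_0}$ is the fixpoint net of an involution $g$ of
$A_\Gamma$.

For $\sqrt8\,\Z\subset\sqrt2\,\Z$ and for $D_8\subset E_8$, the smallest positive lowest weight of
$A_{\Gamma_0}$ is $1/16$ and $1/2$, respectively. In both cases this is $c/16$, which proves the
last claim. A $g$-twisted representation of $A_\Gamma$ cannot contain the vacuum representation.
By Lemma \ref{l-ker}, its restriction to $A_{\Gamma_0}$ contains only non-vacuum sectors. Thus
$h(g)\ge c/16$, and equality holds by Theorem \ref{t-aut}.

Finally, a $g^{\otimes n}$-twisted representation of $A_\Gamma^{\otimes n}$ restricts to $g$-twisted
representations of the $n$ factors. Its Hamiltonian is the sum of theirs, as in the proof of
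Theorem \ref{t-main}. So equality persists for tensor powers. \qed

\begin{rema}
1. Theorem \ref{t-aut} strengthens the existence statement of \cite[Theorem 4.2]{mue} for
diffeomorphism covariant nets. The accompanying formula for the sum of the squared dimensions is
not generalized here.

2. For $g$ of infinite order we have not shown that $L_0$ has eigenvectors in the irreducible
$g$-twisted representations. This is the only reason for the hypothesis in Theorem
\ref{t-aut}(ii).

3. We have not classified the pairs $(A,g)$ with $h(g)=c/16$, and we do not know the best constant
for automorphisms of a given odd order.
\end{rema}

\end{document}
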